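\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}

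\title{On the free product $\Z^2*\Z$ in higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every lattice in an absolutely simple linear Lie group of real rank at least two contains a Zariski dense, undistorted copy of $\Z^2*\Z$, provided that the Lie algebra is neither $\mathfrak{sl}(3,\R)$ nor $\mathfrak{su}(n,n)$ with $n$ odd. The same holds for the lattices of $\SL(3,\R)$ defined by Hermitian forms over fields.

We deduce that $\Z^2*\Z$ embeds in every non-uniform lattice of a higher rank simple linear Lie group, with the possible exception of the commensurability class of $\SL(3,\Z)$. That case, which is a question of Kapovich, is not settled here.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A subgroup of a lattice $\Gamma$ in a simple Lie group $G$ is \emph{thin} if it is Zariski dense and has infinite index. The ping-pong argument of Tits \cite{Tits72} provides free thin subgroups, and the work of Kahn--Labourie--Mozes \cite{KLM} provides surface subgroups in many uniform lattices. All these groups are word hyperbolic.

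When $G$ has real rank at least two, $\Gamma$ contains copies of $\Z^2$ acting on flats of the symmetric space \cite{PR72}. It is much less clear whether a thin subgroup can contain one of them. The simplest candidate for such a subgroup is the free product $\Z^2*\Z$.

\begin{question}\label{Q:main}
Which lattices in higher rank simple Lie groups contain $\Z^2*\Z$?
\end{question}

For $\SL(3,\Z)$ this was asked by Kapovich (see \cite{DT}). The difficulty is that the elements of a flat come close to the walls of the Weyl chambers, where they do not contract flag manifolds to a point. Douba--Tsouvalas \cite{DT} and Dey--Hurtado \cite{DH} found obstructions to ping-pong in $\SL(3,\Z)$. On the other hand, Douba--Kubrak--Tsouvalas \cite{DKT} proved that every lattice in $\SL_3$ over a non-archimedean local field contains an undistorted $\Z^2*\Z$.

Some lattices contain $\Z^2*\Z$ for an easy reason, for instance because they contain a Bianchi group. This does not help for uniform lattices, which have no non-trivial unipotent elements, and may have no semisimple subgroup defined over the ground field to reduce to. Wang \cite{Wang} studied right-angled Artin subgroups generated by singular elements, but a lattice need not have any such element either. Finally, the combination theorems of \cite{DGK,DT26} build free products and amalgams by enlarging the ambient group or its field of coefficients, which we are not free to do.

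\subsection{Thin subgroups containing flats}

All Lie groups below are connected and linear. A simple Lie group is \emph{absolutely simple} if its Lie algebra is not complex. A finitely generated subgroup is \emph{undistorted} if its orbit map to the symmetric space is a quasi-isometric embedding.

\begin{theorem}\label{thm:main}
Let $G$ be an absolutely simple Lie group of real rank at least two, whose Lie algebra is neither $\mathfrak{sl}(3,\R)$ nor $\mathfrak{su}(n,n)$ with $n$ odd. Then every lattice of $G$ contains a Zariski dense, undistorted subgroup isomorphic to $\Z^2*\Z$.
\end{theorem}

This answers Question \ref{Q:main} for all lattices of $\SL(n,\R)$ with $n\geq4$, of $\Sp(2n,\R)$, of the simple groups $\mathrm{SO}(p,q)$ and of the real forms of the exceptional groups, in higher rank. The subgroups we obtain are thin, because higher rank lattices have finite abelianization. In rank two their abelian factor has the largest possible rank, and the proof gives the same conclusion for most orthogonal groups.

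\begin{corollary}\label{cor:flats}
Let $G$ be absolutely simple of real rank two with Lie algebra other than $\mathfrak{sl}(3,\R)$, or let $G$ have Lie algebra $\mathfrak{so}(p,q)$ with $p>q\geq2$. Then every lattice of $G$ has a finitely presented, undistorted, thin subgroup whose locally symmetric space contains a compact immersed maximal flat.
\end{corollary}

To prove these results, we look for a single matrix coefficient which has the same order as the norm on the whole of $\Z^2$. Such a coefficient is a sum of exponentials indexed by weights, and its terms have to add up to zero at the identity. They therefore cannot all be positive. We get around this by choosing the flat so that the negative terms correspond to weights in the interior of the weight polygon, which do not matter at infinity. When some root has large multiplicity, a dimension count replaces the signs.

\subsection{Lattices of $\SL(3,\R)$ and non-uniform lattices}

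For $\SL(3,\R)$ there is no room for an interior weight, and the arithmetic of the lattice matters. A lattice of $\SL(3,\R)$ is of \emph{Hermitian type} if it comes from a ternary Hermitian form over a quadratic extension of number fields (see Section \ref{sec:SL3}). This class contains uniform lattices, as well as all non-uniform lattices that are not commensurable with a conjugate of $\SL(3,\Z)$.

\begin{theorem}\label{thm:SL3}
Every lattice of Hermitian type in $\SL(3,\R)$ contains a Zariski dense, undistorted subgroup isomorphic to $\Z^2*\Z$.
\end{theorem}

The proof of Theorem \ref{thm:SL3} uses a flat whose eigenvalue ratios are discrete. It is a real counterpart of the ping-pong in \cite{DKT}, and may be known to experts. Discrete copies of $\Z^2*\Z$ in $\SL(3,\R)$ are, to our recollection, due to Soifer. The main contribution of this article is Theorem \ref{thm:main}, which makes no such arithmetic assumption.

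\begin{corollary}\label{cor:nonunif}
Let $\Gamma$ be a non-uniform lattice in a simple Lie group $G$ of real rank at least two. Then $\Gamma$ contains $\Z^2*\Z$, unless possibly $G=\SL(3,\R)$ and $\Gamma$ is commensurable with a conjugate of $\SL(3,\Z)$.
\end{corollary}

We do not answer Question \ref{Q:main} for $\SL(3,\Z)$, and Remark \ref{rmk:limit} shows that our criterion cannot apply to it. We also leave aside the lattices of $\SL(3,\R)$ built from cubic division algebras, and the uniform lattices of complex groups and of $\SU(n,n)$ with $n$ odd.

\subsection{Organization of the paper}

Section \ref{sec:reminders} collects the facts about lattices and representations that we use. Section \ref{sec:pingpong} proves the ping-pong criterion. Sections \ref{sec:signs} and \ref{sec:mult} verify it for small and for large root multiplicities, which yields Theorem \ref{thm:main}. Section \ref{sec:SL3} treats $\SL(3,\R)$ and non-uniform lattices.

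\section{Reminders about lattices and proximal representations}\label{sec:reminders}

Until the last subsection, $G$ is absolutely simple and non-compact. We may take $G=\mathbf G(\R)$ with $\mathbf G$ algebraically simply connected. Indeed, lattices lift to finite covers, and a non-trivial free product of infinite groups has trivial center, so it survives in the quotient.

Fix a maximal compact subgroup $K$, a Cartan subspace $\fa$ of the Lie algebra $\fg$, and a system of simple restricted roots. Let $P=MAN$ be the corresponding minimal parabolic subgroup. We call the points of $G/P$ \emph{flags}. Let $T$ be a maximal torus of the identity component of $M$, so that $TA$ is the identity component of a Cartan subgroup.

An element of $G$ is \emph{loxodromic} if it is conjugate to $m\exp H$, with $m\in M$ and $H$ in the open Weyl chamber. It has an attracting flag $F^+$ and a repelling flag $F^-$. Its positive powers move every flag transverse to $F^-$ towards $F^+$.

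\subsection{Lattices}

\begin{theorem}\label{thm:facts}
Let $\Gamma$ be a lattice of $G$.
\begin{enumerate}
\item $\Gamma$ is Zariski dense \textup{(Borel)}, and all its orbits in $G/P$ are dense \cite[Lm.~8.5]{Mostow}.
\item Some conjugate of $\Gamma$ meets $TA$ in a uniform lattice of $TA$ \cite[Thm.~2.8]{PR72}.
\item $\Gamma$ contains a loxodromic element which generates a Zariski dense subgroup of a maximal torus of $\mathbf G$ \cite[Thm.~2]{PR03}.
\end{enumerate}
\end{theorem}

\begin{definition}
A \emph{flat subgroup} is a non-trivial, discrete, torsion-free subgroup $\Delta$ of $TA$. The map $t\exp H\mapsto H$ identifies $\Delta$ with a lattice in a subspace of $\fa$, which we call the \emph{span} of $\Delta$.
\end{definition}

\begin{lemma}\label{lm:dense}
Every lattice has a conjugate $\Gamma$ with the following property. For $1\leq k\leq\dim\fa$, the spans of the flat subgroups of rank $k$ of $\Gamma$ are dense among the $k$-dimensional subspaces of $\fa$.
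\end{lemma}
\begin{proof}
Take the conjugate given by Theorem \ref{thm:facts}(2). The abelian group $\Gamma\cap TA$ projects onto a lattice of $\fa$, whose rational subspaces are dense. Given such a subspace, choose a basis of it in this lattice and lift the basis to $\Gamma\cap TA$.
\end{proof}

\subsection{Proximal representations}

Let $V$ be a non-trivial irreducible representation of $G$, of finite dimension over $\R$ or $\C$. Write $V=\bigoplus V_\chi$ for its decomposition into restricted weight spaces, and $\pi_\chi$ for the projections. We fix a $K$-invariant inner product for which this decomposition is orthogonal, and we denote by $\norm g$ the operator norm of $g\in G$ on $V$. For $t\in T$ and $H\in\fa$ we have
\begin{equation}\label{eq:norm}
\log\norm{t\exp H}=\mu(H),\qquad\text{where }\mu(H):=\max_\chi\chi(H).
\end{equation}
The weights span $\fa^*$ and their sum with multiplicities is zero. Hence $\mu(H)$ is bounded above and below by positive multiples of $\abs H$.

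The representation is \emph{proximal} if its highest weight space is a line. The same then holds for $V^*$. Let $v_0\in V$ and $\varphi_0\in V^*$ span these two lines, which are both preserved by $P$.

\begin{definition}
A \emph{flag pair} over the flag $hP$ is a pair $(v,\varphi)$ of non-zero multiples of $hv_0$ and $h\varphi_0$.
\end{definition}

If $V$ has a non-degenerate invariant bilinear form $B$, then $(v,B(v,\cdot))$ is a flag pair whenever the line of $v$ is in the orbit of the line of $v_0$.

Let $g$ be loxodromic, and let $(v^\pm,\varphi^\pm)$ be flag pairs of unit vectors over its flags $F^\pm$. The weight decomposition gives scalars $\theta_m$ of modulus one such that
\begin{equation}\label{eq:lox}
\frac{g^m}{\norm{g^m}}-\theta_m\,v^\pm\otimes\varphi^\mp\longrightarrow0\qquad\text{as }m\to\pm\infty.
\end{equation}

\section{Dominating matrix coefficients}\label{sec:pingpong}

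\begin{definition}
A flag pair $(v,\varphi)$ of a proximal representation \emph{dominates} a flat subgroup $\Delta$ if
\[
\liminf_{a\to\infty,\ a\in\Delta}\ \frac{\abs{\varphi(av)}}{\norm a}>0.
\]
\end{definition}

The following criterion is a quantitative form of the ping-pong argument of \cite{Tits72}. It does not require the elements of $\Delta$ to be contracting.

\begin{proposition}\label{prop:pingpong}
Let $\Delta$ be a flat subgroup of a lattice $\Gamma$, and suppose that some flag pair dominates $\Delta$. Then there are a finite index subgroup $\Delta'$ of $\Delta$ and a loxodromic element $g\in\Gamma$ such that the natural map $\Delta'*\langle g\rangle\to\Gamma$ is injective, with Zariski dense and undistorted image.
\end{proposition}

We first choose the element $g$.

\begin{lemma}\label{lm:g}
Let $\Delta$ be a flat subgroup of a lattice $\Gamma$, and let $\mathcal O\subset G/P$ be open and non-empty. There is a loxodromic $g\in\Gamma$, both of whose flags lie in $\mathcal O$, such that $\langle\Delta',g^m\rangle$ is Zariski dense for every finite index subgroup $\Delta'$ of $\Delta$ and every $m\neq0$.
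\end{lemma}
\begin{proof}
Let $g_0\in\Gamma$ be given by Theorem \ref{thm:facts}(3), with maximal torus $\mathbf S$ and flags $F_0^\pm$. By Theorem \ref{thm:facts}(1), some $\Gamma$-conjugate $h$ of $g_0$ has its attracting flag in $\mathcal O$.

Choose $X\neq0$ in the Lie algebra of the Zariski closure of $\Delta$. Let $\mathcal U$ be the set of $y\in\mathbf G$ such that $\Ad(y^{-1})X$ has a non-zero component in every root space of $\mathbf S$ in $\fg_\C$. This set is Zariski open, and it is non-empty since $\fg_\C$ is irreducible. Pick $\gamma\in\Gamma\cap\mathcal U$ such that both flags $\gamma F_0^\pm$ are transverse to the repelling flag of $h$. Then $h^j\gamma F_0^\pm\in\mathcal O$ for all $j\geq j_0$, for some $j_0\geq1$.

The Zariski closure of the semigroup $\{h^j: j\geq j_0\}$ is a group, so it contains the identity. Hence $y=h^j\gamma$ lies in $\mathcal U$ for some $j\geq j_0$. Set $g=yg_0y^{-1}$. Each non-zero power of $g$ generates a Zariski dense subgroup of the connected group $y\mathbf Sy^{-1}$. The complex Lie algebra of the Zariski closure of $\langle\Delta',g^m\rangle$ is thus stable under this torus, and it contains $X$. It therefore contains all the root spaces of the torus, and equals $\fg_\C$.
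\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pingpong}]
Let $(v,\varphi)$ be a dominating pair of unit vectors. There are $c\in(0,1/4]$ and a finite index subgroup $\Delta'$ such that every $a\in\Delta'-\{1\}$ satisfies $\abs{\varphi(av)}\geq4c\norm a$ and $\norm a\geq1/c$. For such an element $a$, and for unit vectors $x,\psi$ with $\norm{x-v}\leq c$ and $\norm{\psi-\varphi}\leq c$, we get
\begin{equation}\label{eq:robust}
\abs{\psi(ax)}\geq2c\norm a.
\end{equation}

Use Lemma \ref{lm:g} to find $g$ with unit flag pairs $(v^\pm,\varphi^\pm)$ such that $\norm{v^\pm-v}\leq c/2$ and $\norm{\varphi^\pm-\varphi}\leq c/2$. After replacing $g$ by a power, we may assume that for all $m\neq0$ we have $\norm{g^m}\geq1/c$, and that the left-hand side of \eqref{eq:lox} has norm at most $c^2/2$.

Let $\mathcal C$ be the set of non-zero multiples of the unit vectors $x$ with $\norm{x-v}\leq c$. Take such a unit vector $x$, an element $a\in\Delta'-\{1\}$ and $m\neq0$. By \eqref{eq:robust},
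\[
g^max=\theta_m\norm{g^m}\,\varphi^\mp(ax)\,(v^\pm+e)\qquad\text{with }\norm e\leq c/4.
\]
The normalization of $v^\pm+e$ is within $c/2$ of $v^\pm$, so $g^max\in\mathcal C$. Moreover
\[
\norm{g^max}\geq c\norm{g^m}\norm a\geq(\norm{g^m}\norm a)^{1/2}.
\]
By induction, every product $w=g^{m_1}a_1\cdots g^{m_r}a_r$ with $r\geq1$, $m_j\neq0$ and $a_j\in\Delta'-\{1\}$ satisfies
\begin{equation}\label{eq:growth}
\log\norm w\geq\frac12\sum_{j=1}^r\bigl(\log\norm{g^{m_j}}+\log\norm{a_j}\bigr)>0.
\end{equation}

Each element of $\Delta'*\langle g\rangle$ is conjugate to such a product or into a factor. This proves injectivity. By \eqref{eq:norm}, and since $g$ is loxodromic, the sum in \eqref{eq:growth} is at least a fixed positive multiple of the word length of $w$. Fix $a_0\in\Delta'-\{1\}$. Any element becomes a product of this form after multiplication by $1$ or $g$ on the left and by $1$ or $a_0$ on the right. As $\log\norm w$ is at most a fixed multiple of the displacement of the base point of $G/K$ by $w$, the subgroup is undistorted. It is Zariski dense by Lemma \ref{lm:g}.
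\end{proof}

\section{Domination by positivity}\label{sec:signs}

\subsection{Outer weights}

Given a flag pair $(v,\varphi)$, set $c_\chi=\varphi(\pi_\chi v)$. Then
\[
\varphi(\exp(H)v)=\sum_\chi c_\chi e^{\chi(H)}\qquad\text{and}\qquad\sum_\chi c_\chi=\varphi(v)=0.
\]

\begin{definition}
Let $\fb\neq0$ be a subspace of $\fa$. A weight $\chi$ is \emph{outer} for $\fb$ if $\chi(H)=\mu(H)$ for some non-zero $H\in\fb$. A flag pair is \emph{positive on $\fb$} if, for every outer weight $\chi$, the number $c_\chi$ is real and positive and $T$ acts trivially on $V_\chi$.
\end{definition}

Since $T$ is compact and connected, the last condition is automatic when $V_\chi$ is a real line. The zero weight is never outer.

\begin{lemma}\label{lm:positive}
Suppose that a flag pair is positive on a subspace $\fb$ of dimension $k$. Then every lattice of $G$ contains a Zariski dense, undistorted copy of $\Z^k*\Z$.
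\end{lemma}
\begin{proof}
By compactness of the unit sphere of $\fb$, there is $\delta>0$ such that $\chi(H)\leq\mu(H)-\delta\abs H$ for all $H\in\fb$ and all weights $\chi$ that are not outer. These weights are thus not outer for nearby subspaces either, so the pair is positive on these subspaces as well. By Lemma \ref{lm:dense}, we may assume that $\fb$ is the span of a flat subgroup $\Delta$ of the lattice. For $a=t\exp H\in\Delta$ we have
\[
\varphi(av)=\sum_{\chi\text{ outer}}c_\chi e^{\chi(H)}+O\bigl(e^{\mu(H)-\delta\abs H}\bigr).
\]
The terms of the sum are positive, and when $H\neq0$ one of them has $\chi(H)=\mu(H)$. So the pair dominates $\Delta$, and Proposition \ref{prop:pingpong} applies.
\end{proof}

\subsection{Long roots of multiplicity one}

\begin{proposition}\label{prop:long}
Suppose that the restricted root system is of type $A_n$ with $n\geq3$, $D_n$ with $n\geq4$, $E_6$, $E_7$, $E_8$ or $F_4$, and that the long roots have multiplicity one. Then a flag pair of the adjoint representation is positive on some plane.
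\end{proposition}
\begin{proof}
The highest root is long, so $V=\fg$ is proximal. The long roots contain a system of type $A_3$. Choose $\mathfrak{sl}_2$-triples for its simple roots. The Serre relations hold, since each bracket that they require to vanish has a weight longer than any root. We obtain a subalgebra $\mathfrak{sl}(4,\R)\subset\fg$ whose diagonal matrices lie in $\fa$. Its elementary matrices $E_{ij}$, for $i\neq j$, span the root spaces of long roots $\beta_{ij}$ with coroots $h_{ij}=E_{ii}-E_{jj}$.

Let $\fb=\{\diag(t_1,t_2,t_3,0): t_1+t_2+t_3=0\}$. We claim that every outer weight is one of the six roots $\beta_{ij}$ with $i,j\leq3$. Let $\beta$ be any other root. Since the $\beta_{ij}$ are long, $\beta(h_{ij})\in\{0,\pm1\}$ for $i,j\leq3$. Let $H\in\fb$ be non-zero. Up to renumbering, $t_1\geq t_2\geq t_3$, so that $t_1>0>t_3$.
\begin{itemize}
\item If $t_2\geq0$, then $H=t_1h_{13}+t_2h_{23}$ and $\beta(H)\leq t_1+t_2=-t_3$.
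\item If $t_2\leq0$, then $H=-t_2h_{12}-t_3h_{13}$ and $\beta(H)\leq-t_2-t_3=t_1$.
\end{itemize}
In both cases $\beta(H)<t_1-t_3=\beta_{13}(H)$, which proves the claim.

Now consider
\[
v=\begin{pmatrix}1&1&1&-3\\1&1&1&-3\\1&1&1&-3\\1&1&1&-3\end{pmatrix}\in\mathfrak{sl}(4,\R).
\]
This matrix is nilpotent of rank one, so its line is conjugate to $\R E_{14}$. The Weyl group is transitive on long roots, so this line is in the $G$-orbit of the highest root space. If $B$ is the Killing form, $(v,B(v,\cdot))$ is therefore a flag pair. On $\mathfrak{sl}(4,\R)$ the form $B$ is a positive multiple of the trace form. Hence $c_{\beta_{ij}}$ is a positive multiple of $v_{ij}v_{ji}=1$ for $i,j\leq3$.
\end{proof}

\subsection{Orthogonal groups and $G_2$}

\begin{proposition}\label{prop:orth}
If $\fg$ is $\mathfrak{so}(p,q)$ with $p>q\geq2$, or the split form of $G_2$, then some flag pair is positive on $\fa$.
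\end{proposition}
\begin{proof}
Let $V$ be $\R^{p+q}$, or the seven-dimensional representation of $G_2$, with its invariant symmetric form $B$. In both cases $G$ is transitive on isotropic lines. The non-zero weights have multiplicity one and come in opposite pairs. The zero weight space $V_0$ is non-zero and definite, and we choose the sign of $B$ so that $V_0$ is negative.

For $\chi\neq0$, choose $v_\chi\in V_\chi$ so that $B(v_\chi,v_{-\chi})=1$. Add a vector of $V_0$ to $\sum_{\chi\neq0}v_\chi$ to obtain an isotropic vector $v$. The flag pair $(v,B(v,\cdot))$ has $c_\chi=1$ for all $\chi\neq0$.
\end{proof}

\subsection{Symplectic groups}

\begin{proposition}\label{prop:symp}
If $G=\Sp(2n,\R)$ with $n\geq3$, then some flag pair is positive on a plane.
\end{proposition}
\begin{proof}
Index a basis $(e_s)$ of $\R^{2n}$ by $s=1,\dots,n,-1,\dots,-n$, in this cyclic order. We take $\omega(e_s,e_{-s})=\sgn s$ and all other products zero. Let $e_s$ have weight $\varepsilon_s=-\varepsilon_{-s}$. Let $V$ be the kernel of $\omega$ in $\Lambda^2\R^{2n}$, with the symmetric form $B$ induced by $\omega$. Its non-zero weights are the $\varepsilon_s+\varepsilon_t$ with $t\neq\pm s$, each of multiplicity one.

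Choose the plane $\fb$ so that the restrictions of the $\varepsilon_s$ are the vertices of a regular $2n$-gon, in the given cyclic order. A non-zero linear form takes its two largest values on these vertices at consecutive ones, however ties are broken. The outer weights are therefore the sums $\varepsilon_s+\varepsilon_t$ with $s$ and $t$ consecutive.

Given $x,y\in\R^{2n}$, put $r_s=(x_s,y_s)\in\R^2$ and $[s,t]=\det(r_s,r_t)$. If $x$ and $y$ are independent and
\begin{equation}\label{eq:iso}
\omega(x,y)=\sum_{i=1}^n[i,-i]=0,
\end{equation}
then $v=x\wedge y$ gives a flag pair $(v,B(v,\cdot))$, for which
\[
c_{\varepsilon_s+\varepsilon_t}=\sgn(st)\,[s,t]\,[-s,-t].
\]
Take non-zero vectors $r_s$ whose arguments $\vartheta_s$ satisfy
\begin{gather*}
0<\vartheta_1<\dots<\vartheta_n<\tfrac{\pi}{10},\qquad\vartheta_{-1}=\tfrac{9\pi}{10},\qquad\vartheta_{-2}=\tfrac{17\pi}{10},\\
\tfrac{24\pi}{10}<\vartheta_{-3}<\dots<\vartheta_{-n}<\tfrac{25\pi}{10}.
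\end{gather*}
If $t$ is the successor of $s$, then $[s,t]>0$, with the single exception $[-n,1]<0$. Hence all outer coefficients are positive. Moreover $[2,-2]<0$, and $[i,-i]>0$ for $i\neq2$. We can thus achieve \eqref{eq:iso} by adjusting the length of $r_2$, which changes no sign.
\end{proof}

\subsection{Unitary groups of signature $(n,n)$}

\begin{proposition}\label{prop:unit}
If $G=\SU(n,n)$ with $n$ even, then some flag pair is positive on a plane.
\end{proposition}
\begin{proof}
Use the skew-Hermitian form with matrix $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ on $\C^n\oplus\C^n$. Then $A$ consists of the matrices $\diag(D,D^{-1})$ with $D=\diag(e^{\varepsilon_1},\dots,e^{\varepsilon_n})$. The torus $T$ consists of the matrices $\diag(t,t)$ with $t$ diagonal, unitary and of determinant one.

Let $V=\Lambda^n\C^{2n}$, with the bilinear form given by the wedge product. Its weights are the sums $\sum m_i\varepsilon_i$ with $m_i\in\{0,\pm1\}$, where an even number of the $m_i$ vanish. For $I\subset\{1,\dots,n\}$, set $\chi_I=\sum_{i\in I}\varepsilon_i-\sum_{i\notin I}\varepsilon_i$. The space $V_{\chi_I}$ is a line on which $T$ acts by $\det t=1$. In particular $V$ is proximal.

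Let $\fb$ be the plane on which $\varepsilon_i$ is an affine function of $i$. At most one $\varepsilon_i$ vanishes on a given non-zero vector of $\fb$. Each outer weight is therefore some $\chi_I$, where $I$ is an initial or a final segment.

Let $S$ be a real symmetric $n\times n$ matrix. The columns of $\left(\begin{smallmatrix}S\\1\end{smallmatrix}\right)$ span a maximal isotropic subspace, so their wedge product $v$ gives a flag pair $(v,v\wedge\cdot)$. For $a=\diag(D,D^{-1})$,
\[
v\wedge av=\det\begin{pmatrix}S&DS\\1&D^{-1}\end{pmatrix}=\frac{\det(S-DSD)}{\det D}.
\]
Letting $\varepsilon_i\to+\infty$ for $i\in I$ and $\varepsilon_i\to-\infty$ otherwise, we find
\[
c_{\chi_I}=(-1)^{\abs I}\det S_I\,\det S_{I^c},
\]
where $S_I$ denotes a principal submatrix. Take $S$ block diagonal, with $n/2$ blocks equal to $\left(\begin{smallmatrix}1&2\\2&1\end{smallmatrix}\right)$. For an initial or final segment $I$, the coefficient is $(-3)^{n/2}$ if $\abs I$ is even, and $-(-3)^{n/2-1}$ if $\abs I$ is odd. These two numbers have the same sign, which we make positive by rescaling the covector.
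\end{proof}

\section{Domination by general position}\label{sec:mult}

\subsection{Roots of large multiplicity}

\begin{proposition}\label{prop:mult}
Suppose that $G$ has real rank at least two, and that some simple restricted root $\alpha$ satisfies $d:=\dim\fg_\alpha+\dim\fg_{2\alpha}\geq3$. Then every lattice of $G$ contains a Zariski dense, undistorted copy of $\Z^2*\Z$.
\end{proposition}

By \cite{Tits71}, there is a real proximal representation $V$ whose highest weight $\chi$ is a positive multiple of the fundamental weight of $\alpha$. Every other weight is obtained from $\chi-\alpha$ by subtracting a non-negative integer combination of simple roots. Set
\[
V'=\bigoplus_{j\geq0}V_{\chi-j\alpha},\qquad\pi=\sum_{j\geq0}\pi_{\chi-j\alpha}.
\]

\begin{lemma}\label{lm:generic}
For almost every flag, the flag pairs $(v,\varphi)$ over it satisfy
\[
\varphi(\pi_\chi v)\neq0\qquad\text{and}\qquad\varphi(b\,\pi v)\neq0\quad\text{for all }b\in TA.
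\]
\end{lemma}
\begin{proof}
The first condition is Zariski open, and it is non-empty by irreducibility.

Let $L$ be the centralizer of $\ker\alpha$. Let $LU^+\supset P$ and $LU^-$ be the associated pair of opposite parabolic subgroups. Since the rank is at least two, $U^+$ and $U^-$ are non-trivial. Their Lie algebras generate a non-zero ideal, hence all of $\fg$. The projection $\pi$ commutes with $L$ and satisfies $\pi u=\pi$ for $u\in U^-$, while $U^+$ acts trivially on $V'$.

The minimal parabolic subgroups of $L$ form a sphere $\mathcal S$ of dimension $d$, and $L$ is transitive on pairs of distinct points of $\mathcal S$. Let $v_0^*$ be the coordinate along $v_0$ in the weight decomposition. By taking stabilizers, we identify with $\mathcal S$ both the $L$-orbit of $[v_0]$ in $\mathbb P(V')$ and the $L$-orbit of $[v_0^*]$ in $\mathbb P(V'^*)$. The stabilizers of $[v_0]$ and $[v_0^*]$ are opposite, and $v_0^*(v_0)\neq0$. On the other hand, $v_0^*$ vanishes on the image of $v_0$ by the reflection in $\alpha$. So a vector and a covector in these orbits pair to zero exactly when they define the same point of $\mathcal S$.

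For a flag $F$ with flag pair $(v,\varphi)$, put $\xi(F)=[\pi v]$ and $\eta(F)=[\varphi|_{V'}]$. On the open orbit of $LU^-$ in $G/P$, the map $\xi$ is well defined, smooth, $\mathcal S$-valued, $L$-equivariant and $U^-$-invariant. On the open orbit of $LU^+$, the map $\eta$ has the same properties with $U^+$ in place of $U^-$. The intersection $\Omega$ of these orbits is $L$-invariant and has full measure. For $F\in\Omega$ and $b\in L$,
\begin{equation}\label{eq:incidence}
\varphi(b\,\pi v)=0\quad\Longleftrightarrow\quad b\,\xi(F)=\eta(F).
\end{equation}

Suppose that $\xi=\eta$ on all of $\Omega$. Then $\xi$ is killed by the vector fields coming from both $U^+$ and $U^-$, hence by all of $\fg$. It is therefore locally constant, which contradicts its $L$-equivariance. So the analytic function $h\mapsto(h\varphi_0)(\pi hv_0)$ on $G$ is non-zero, and $\xi\neq\eta$ almost everywhere.

The sphere $\mathcal S$ is the union of a $TA$-fixed point and of a copy of $\fg_{-\alpha}\oplus\fg_{-2\alpha}$, on which $TA$ acts linearly. The group $A$ acts on it through a one-dimensional quotient, and the orbits of the compact torus $T$ have dimension at most $\lfloor d/2\rfloor$. The orbits of $TA$ thus have dimension at most $1+\lfloor d/2\rfloor<d$. It follows that
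\[
Z=\{(x,y)\in\mathcal S\times\mathcal S: y\in TA\,x\}
\]
has measure zero. If $\xi(F)\neq\eta(F)$, the map $\ell\mapsto(\xi(\ell F),\eta(\ell F))$ is a submersion from $L$ to $\mathcal S\times\mathcal S$, so it avoids $Z$ for almost every $\ell$. By Fubini's theorem, $(\xi(F),\eta(F))\notin Z$ for almost every $F$. We conclude with \eqref{eq:incidence}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mult}]
The maximal tori of $M$ are conjugate, so each element of the Weyl group has a representative $w\in K$ which normalizes $T$. Choose a flag pair $(v,\varphi)$ whose translates by the inverses of these finitely many representatives all satisfy Lemma \ref{lm:generic}. By Lemma \ref{lm:dense}, a conjugate of the lattice has a flat subgroup $\Delta\simeq\Z^2$ such that no non-zero vector of its span lies in two distinct root hyperplanes. We show that $(v,\varphi)$ dominates $\Delta$.

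Otherwise, there are $a_k=t_k\exp H_k\to\infty$ in $\Delta$ with $\varphi(a_kv)/\norm{a_k}\to0$. After extracting a subsequence and conjugating by one of the representatives, we may assume that the $H_k$ lie in the closed positive chamber. We may also assume that $t_k\to t$, that $H_k/\abs{H_k}$ converges, and that $\alpha(H_k)\to s\in[0,\infty]$. Note that $\norm{a_k}=e^{\chi(H_k)}$.

If $s=\infty$, then $a_k/\norm{a_k}\to\pi_\chi$, so $\varphi(\pi_\chi v)=0$. If $s<\infty$, the limit direction lies in $\ker\alpha$ and hence in no other root hyperplane. All the other simple roots then tend to infinity along $H_k$, so
\[
\frac{a_k}{\norm{a_k}}\longrightarrow t\sum_je^{-js}\pi_{\chi-j\alpha}=e^{-\chi(H)}\,t\exp(H)\,\pi
\]
for any $H\in\fa$ with $\alpha(H)=s$. Thus $\varphi(t\exp(H)\pi v)=0$. Both cases contradict Lemma \ref{lm:generic}. So the pair dominates $\Delta$, and Proposition \ref{prop:pingpong} applies.
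\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:mult}, we may assume that every simple root satisfies $\dim\fg_\alpha+\dim\fg_{2\alpha}\leq2$. According to the table of root multiplicities \cite[Ch.~X, Table VI]{Helgason}, $\fg$ is then split, or is one of $\mathfrak{so}(q+2,q)$, $\mathfrak{su}(n,n)$ and $\mathfrak e_{6(2)}$. The last algebra has restricted root system $F_4$, with long roots of multiplicity one. In each remaining case, a flag pair is positive on a plane:
\begin{itemize}
\item for split $A_n$ ($n\geq3$), $D_n$ ($n\geq4$), $E_6$, $E_7$, $E_8$, $F_4$, and for $\mathfrak e_{6(2)}$, by Proposition \ref{prop:long};
\item for split $B_n$ ($n\geq2$), split $G_2$, and $\mathfrak{so}(q+2,q)$, by Proposition \ref{prop:orth};
\item for split $C_n$ ($n\geq3$), by Proposition \ref{prop:symp};
\item for $\mathfrak{su}(n,n)$ with $n$ even, by Proposition \ref{prop:unit}.
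\end{itemize}
Lemma \ref{lm:positive} now gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flats}]
In rank two, the factor $\Z^2$ constructed above is conjugate to a uniform lattice of $TA$, so it acts cocompactly on a maximal flat. For $\mathfrak{so}(p,q)$, apply Proposition \ref{prop:orth} and Lemma \ref{lm:positive} with $\fb=\fa$.
\end{proof}

\section{Lattices of $\SL(3,\R)$ and non-uniform lattices}\label{sec:SL3}

\subsection{Lattices of Hermitian type}

Let $k\subset\R$ be a totally real number field. Let $E\subset\R$ be a quadratic extension of $k$ which is complex over all the other real places of $k$. Let $h$ be a non-degenerate Hermitian form on $E^3$, relative to $E/k$, which is definite at these other places. Then $\SU(h,\mathcal O_E)$ is a lattice of $\SL(3,\R)$. It is uniform if $k\neq\Q$.

A lattice is of \emph{Hermitian type} if it is commensurable with a conjugate of such a group. Every non-uniform lattice of $\SL(3,\R)$ is of Hermitian type or commensurable with a conjugate of $\SL(3,\Z)$. We refer to \cite[Ch.~6 and 18]{Morris} for these facts.

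\begin{proof}[Proof of Theorem \ref{thm:SL3}]
Up to conjugation and commensurability, $h$ is diagonal. By Dirichlet's theorem, the rank of $\mathcal O_E^\times$ exceeds that of $\mathcal O_k^\times$ by one. So there is a unit $u>10$ of relative norm one. The lattice contains a finite index subgroup $\Delta$ of
\[
\{\diag(u^{m_1},u^{m_2},u^{m_3}): m_i\in\Z,\ m_1+m_2+m_3=0\}\simeq\Z^2.
\]
In $V=\R^3$, the flag pairs are the pairs of non-zero vectors with $\varphi(v)=0$. Take $v=(1,1,1)$ and $\varphi=(1,2,-3)$. For $a\in\Delta-\{1\}$, the indices at which $m_i$ is largest form a non-empty proper subset of $\{1,2,3\}$. The sum of the corresponding coordinates of $\varphi$ is a non-zero integer. Hence
\[
\abs{\varphi(av)}\geq(1-5/u)\norm a\geq\tfrac12\norm a,
\]
and Proposition \ref{prop:pingpong} applies.
\end{proof}

\begin{remark}\label{rmk:limit}
Let $\Delta$ be a flat subgroup of rank two in a conjugate of $\SL(3,\Z)$. A non-trivial element $\diag(a_1,a_2,a_3)$ of $\Delta$ has distinct eigenvalues, since a repeated one would be a positive rational unit. So each ratio $a_i/a_j$ takes dense values in $\R_{>0}$, even among the elements with $a_ia_j$ arbitrarily large.

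For a flag pair of $\R^3$ we have $\varphi(av)=\sum c_ia_i$ with $\sum c_i=0$. If some $c_i$ vanishes, the pair does not dominate $\Delta$. Otherwise two coefficients $c_i,c_j$ have opposite signs, and domination fails along a sequence with $a_i/a_j\to-c_j/c_i$ and $a_ia_j\to\infty$. The same holds for $(\R^3)^*$. In any other proximal representation, the ratio $\abs{\varphi(av)}/\norm a$ is a multiple of a product of powers of the ratios in these two. So Proposition \ref{prop:pingpong} never applies to $\Delta$.
\end{remark}

\subsection{Non-uniform lattices}

In the cases not yet covered, a non-uniform lattice contains $\Z^2*\Z$ by the classical combination theorem of Klein, in the following form. Let $x\in\C-\R$. If $m$ is a large enough integer, the matrices
\begin{equation}\label{eq:klein}
\begin{pmatrix}1&m\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&mx\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\m&1\end{pmatrix}
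\end{equation}
generate $\Z^2*\Z$. Indeed, the upper and lower triangular groups play ping-pong on the two sides of the unit circle.

\begin{proof}[Proof of Corollary \ref{cor:nonunif}]
By Theorems \ref{thm:main} and \ref{thm:SL3}, we may assume that $G$ is complex or that $G=\SU(n,n)$ with $n\geq3$. By Margulis's arithmeticity theorem, $\Gamma$ is commensurable with the integer points of an isotropic $\Q$-form of $G$ \cite{Morris}. Every rational unipotent element has a power in $\Gamma$. By \eqref{eq:klein}, it is thus enough to find a number field $\Q(x)$ with a non-real embedding, and a homomorphism from $\SL(2,\Q(x))$ to the rational points which has central kernel and preserves unipotence.

If $G$ is complex, the $\Q$-form comes from an isotropic group over an imaginary quadratic field. The Jacobson--Morozov theorem over that field gives the homomorphism.

If $G=\SU(n,n)$, the $\Q$-form is $\SU(h)$. Here $h$ is an isotropic skew-Hermitian form over a central division algebra $\mathcal D$ over an imaginary quadratic field, with an involution $\tau$ of the second kind \cite[Ch.~18]{Morris}. If $\mathcal D$ is commutative, we restrict $h$ to a rational subspace of signature $(2,2)$. Then $\Gamma$ contains a lattice of $\SU(2,2)$, and Theorem \ref{thm:main} applies directly.

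Otherwise $\mathcal D\otimes\R$ is the algebra of complex $d\times d$ matrices, with $d\geq2$. The $\tau$-fixed elements of $\mathcal D$ are dense among the $\tau$-self-adjoint matrices. Twisting $\tau$ by one of them and rescaling $h$ does not change the group, so we may assume that $\tau$ is the adjunction of an indefinite form. The self-adjoint matrices with a non-real eigenvalue then form a non-empty open set. Hence there is $x=\tau(x)$ in $\mathcal D$ such that the field $\Q(x)$ has a non-real embedding. Finally, $h$ has a hyperbolic plane, with matrix $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, on which $\SL(2,\Q(x))$ acts by isometries. Extending this action by the identity on the orthogonal complement gives the required homomorphism.
\end{proof}

\begin{thebibliography}{KLM24}

\bibitem[DGK24]{DGK} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Combination theorems in convex projective geometry}, preprint (2024).

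\bibitem[DH24]{DH} S. Dey and S. Hurtado, \emph{Remarks on discrete subgroups with full limit sets in higher rank Lie groups}, preprint (2024).

\bibitem[DKT25]{DKT} S. Douba, D. Kubrak and K. Tsouvalas, \emph{Ping-pong in the projective plane over a nonarchimedean field}, preprint (2025).

\bibitem[DT23]{DT} S. Douba and K. Tsouvalas, \emph{On regular subgroups of $\mathsf{SL}_3(\R)$}, preprint (2023).

\bibitem[DT26]{DT26} S. Douba and K. Tsouvalas, \emph{On transversality in flag manifolds and linearity of amalgams}, arXiv:2607.28863 (2026).

\bibitem[Hel78]{Helgason} S. Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem[KLM24]{KLM} J. Kahn, F. Labourie and S. Mozes, \emph{Surface groups in uniform lattices of some semi-simple groups}, Acta Math. 232 (2024).

\bibitem[Mor15]{Morris} D. W. Morris, \emph{Introduction to arithmetic groups}, Deductive Press, 2015.

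\bibitem[Mos73]{Mostow} G. D. Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Studies 78, Princeton University Press, 1973.

\bibitem[PR72]{PR72} G. Prasad and M. S. Raghunathan, \emph{Cartan subgroups and lattices in semi-simple groups}, Ann. of Math. 96 (1972), 296--317.

\bibitem[PR03]{PR03} G. Prasad and A. S. Rapinchuk, \emph{Existence of irreducible $\R$-regular elements in Zariski-dense subgroups}, Math. Res. Lett. 10 (2003), 21--32.

\bibitem[Tit71]{Tits71} J. Tits, \emph{Repr\'esentations lin\'eaires irr\'eductibles d'un groupe r\'eductif sur un corps quelconque}, J. Reine Angew. Math. 247 (1971), 196--220.

\bibitem[Tit72]{Tits72} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972), 250--270.

\bibitem[Wan07]{Wang} S. Wang, \emph{Representations of surface groups and right-angled Artin groups in higher rank}, Algebr. Geom. Topol. 7 (2007), 1099--1117.

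\end{thebibliography}
\end{document}
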